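# A homogeneous tree-like continuum that is not the pseudo-arc, and the model companion of the theory of continua

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a nondegenerate homogeneous tree-like metric continuum that is not chainable. Thus the pseudo-arc is not the only homogeneous hereditarily indecomposable metric continuum. We also characterize the co-existentially closed continua topologically, and show that the theory of continua has a model companion, namely the theory of the pseudo-arc. Finally, we show that every nondegenerate hereditarily indecomposable continuous image of the pseudo-arc is a pseudo-arc.

## 1. Introduction

This paper concerns which properties distinguish the pseudo-arc $\mathbb P$ from other hereditarily indecomposable continua.

**Homogeneity.** Bing proved that $\mathbb P$ is homogeneous [Bi1], and that it is the only nondegenerate homogeneous chainable metric continuum [Bi3]. A question going back to F. B. Jones asks whether it is the only nondegenerate homogeneous tree-like metric continuum; see [HO, Question 1]. For homogeneous metric continua, tree-likeness and hereditary indecomposability are equivalent, by Rogers [Ro] and Krupski–Prajs [KP]. Rogers's theorem was recently extended to continuous homogeneity [BPSS]. Hoehn and Oversteegen [HO] proved that the answer is yes in the plane. In general it is no.

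**Theorem A.** *There is a nondegenerate homogeneous, tree-like, hereditarily indecomposable metric continuum that is not chainable.*

**First-order properties.** Bankston [Ba1] carried Robinson's model theory over to compact Hausdorff spaces. A surjection $Y'\to Y$ is *co-existential* (*co-elementary*) if the induced embedding $C(Y)\to C(Y')$ is existential (elementary) in continuous logic; see [EGV, Appendix] for the translation from ultracopowers. A continuum is *co-existentially closed* if every map of a continuum onto it is co-existential.

In [Ba1, 6.5(iv), (vi), (vii)], Bankston asked for a topological classification of these continua, whether they form a co-elementary class, and whether any model complete class of compacta contains a non-Boolean space. They are known to be hereditarily indecomposable and one-dimensional [Ba2], and to have divisible $\check H^1$ [EL]. The only concrete example known was $\mathbb P$ [EGV]. The existence of a model companion is recorded as open in [EL]. We answer all three questions.

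**Theorem B.** *For a nondegenerate continuum $Y$, not necessarily metrizable, the following are equivalent.*

1. *$Y$ is co-existentially closed.*
2. *$Y$ has the following three properties:*
   - **(H)** *it is hereditarily indecomposable;*
   - **(M)** *each of its monotone Hausdorff images has covering dimension at most one;*
   - **(F)** *each of its finite-sheeted covering spaces is trivial.*
3. *$C(Y)$ is elementarily equivalent to $C(\mathbb P)$.*

*Every surjection between such continua is co-elementary, and $\mathrm{Th}(C(\mathbb P))$ is the model companion of the theory of continua. Every nondegenerate hereditarily indecomposable tree-like metric continuum satisfies these conditions.*

The same proof answers another question of [HO].

**Theorem C.** *A nondegenerate hereditarily indecomposable continuum that is a continuous image of a chainable metric continuum is a pseudo-arc.*

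All three theorems rest on the gluing lemma of §2. Theorem A is proved in §§3–6. Theorems B and C are proved in §§7–8, which can be read directly after §2.

The construction for Theorem A uses a recursion on the binary tree. Changing one deep input barely affects the output, and this gives homogeneity. On the other hand, two outputs can be kept apart if all their inputs are apart, and this prevents chainability. The recursion is inspired by the tree-indexed limits of Tsirelson and Vershik [TV] and the colour reduction of Cole and Vishkin [CV]. We also use ideas from Lewis's curves of pseudo-arcs [Le] and from the Fraïssé approach to $\mathbb P$ [IS, Ku].

**Conventions.** Maps are continuous, and continua are metric until §8. We write $I=[0,1]$. Cubes carry the maximum metric, and $d(f,g)$ is the uniform distance. A subcontinuum is *terminal* if every subcontinuum meeting it contains it or is contained in it. Hereditary indecomposability means that all subcontinua are terminal.

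We use standard facts about composants, order arcs and Whitney maps, and the following facts about $\mathbb P$.

- **(P1)** A nondegenerate chainable hereditarily indecomposable continuum is a pseudo-arc [Bi2].
- **(P2)** For surjections $a,b:\mathbb P\to I$ and $\varepsilon>0$, there is a homeomorphism $g$ of $\mathbb P$ with $d(ag,b)<\varepsilon$ ([IS]; [Ku, Theorem 4.25]). Hence, for every surjection $s:I\to I$, there is a surjection $c:\mathbb P\to I$ with $d(sc,a)<\varepsilon$.
- **(P3)** For each $\varepsilon>0$, any point of $\mathbb P$ can be carried to any sufficiently close point by a homeomorphism moving all points less than $\varepsilon$ [Bi1, Ef].

## 2. Cutting and gluing

The first lemma is a form of the separation argument of Krasinkiewicz and Minc [KM].

**Lemma 2.1.** *Let $U,N$ be open in a continuum $Y$. Let $D\subset N$ be a closed union of terminal subcontinua, each of which meets $U$. Then some map $\lambda:Y\to I$ equals $1$ near $D$, equals $0$ off $N$, and takes only the values $0,1$ off $U$.*

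*Proof.* A continuum in $Y\setminus U$ that meets $D$ meets one of the given terminal continua. It cannot contain that continuum, so it lies in $D$. By the cut wire theorem, $Y\setminus U$ is a disjoint union of closed sets $P\supset D\setminus U$ and $P'\supset Y\setminus(N\cup U)$. Apply Urysohn's lemma to the disjoint closed sets $D\cup P$ and $P'\cup(Y\setminus N)$. ∎

Let $q:Y\to B$ be a surjection of continua. Suppose that, on each fibre, certain maps into $I^n$ are declared *good*. A map $Y\to I^n$ is *good over* $A\subset B$ if it is good on each fibre over $A$.

Say that $\sigma$ can be *grafted onto* $\tau$ at $h\in B$ if $h$ has an open neighbourhood $O$ with the following property. Whenever $S\subset N\subset O$, with $S$ closed in $B$ and $N$ open, some map $Y\to I^n$ is good over $N$, equals $\sigma$ over $S$, and equals $\tau$ over $B\setminus N$.

**Lemma 2.2.** *Suppose $\dim B\le1$. For each $h\in B$, let $\sigma_h$ be good over an open neighbourhood $G_h$ of $h$. Suppose that $\sigma_h$ can be grafted onto $\sigma_{h'}$ at every point of $G_h\cap G_{h'}$. Then, for each $h_0\in B$, some map is good over $B$ and equals $\sigma_{h_0}$ over $h_0$.*

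*Proof.* Choose closed sets $B_i\subset G_{h_i}$, $0\le i\le m$, whose interiors cover $B$, with $h_0$ lying only in $B_0$. Write $\sigma_i=\sigma_{h_i}$.

Take a finite closed cover $(A_k)$ of $B$ with no triple intersections. If it is fine enough, each $A_k$ lies in some $B_{i(k)}$, and each $S_{kl}=A_k\cap A_l$, $k<l$, lies in a neighbourhood $O_{kl}$ for grafting $\sigma_{i(k)}$ onto $\sigma_{i(l)}$.

The sets $S_{kl}$ are pairwise disjoint. Give them pairwise disjoint open neighbourhoods $N_{kl}\subset O_{kl}$, and let $\rho_{kl}$ be the corresponding grafts. When $i(k)=i(l)$, take $\rho_{kl}=\sigma_{i(l)}$. Otherwise arrange that $h_0\notin N_{kl}$.

Over $A_l$, use $\rho_{kl}$ over $N_{kl}$ for each $k<l$, and use $\sigma_{i(l)}$ elsewhere. The definitions over $A_k$ and $A_l$ both give $\sigma_{i(k)}$ over $S_{kl}$, so they combine to give the required map. ∎

## 3. Families of pseudo-arcs

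A *pseudo-arc family* is an open surjection $q:Y\to B$ of continua such that $\dim B\le1$ and every fibre $L_h=q^{-1}(h)$ is a terminal pseudo-arc. Fix one. A map $Y\to I$ is *full* if it maps each fibre onto $I$. Likewise, $s:B\times I\to I$ is *full* if each $s(h,\cdot)$ is onto.

**Lemma 3.1.** *Let $x\in Y$ and $\varepsilon>0$. For all $y$ near $x$, some homeomorphism $L_{q(x)}\to L_{q(y)}$ takes $x$ to $y$ and moves points less than $\varepsilon$.*

*Proof.* Put $L=L_{q(x)}$. Given $\theta>0$, choose a surjection $e:L\to I$ whose point-inverses have diameter less than $\theta$, and extend it to $Y$.

As $y\to x$, we have $L_{q(y)}\to L$ in the Hausdorff metric, so $e(L_{q(y)})\to I$. Rescaling $e|L_{q(y)}$ and applying (P2), we obtain homeomorphisms $g_y:L\to L_{q(y)}$ with $d(eg_y,e|L)\to0$. By compactness, $g_y$ moves points less than $\theta$ when $y$ is near $x$. Then $g_y^{-1}(y)$ is within $2\theta$ of $x$. For small $\theta$, precompose with a homeomorphism given by (P3). ∎

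**Lemma 3.2.** *Let $a:Y\to I$ and $s:B\times I\to I$ be full, and let $\varepsilon:B\to(0,\infty)$ be continuous. There is a full $b:Y\to I$ with*
$$|s(q(y),b(y))-a(y)|<\varepsilon(q(y))\qquad(y\in Y).\tag{1}$$
*If $x\in Y$ and a surjection $b_0:L_{q(x)}\to I$ satisfies (1) on that fibre, we may require $b(x)=b_0(x)$.*

*Proof.* By (P2) we may assume that $x$ and $b_0$ are given. Choose $\kappa>0$ so that $2\kappa<\min\varepsilon$ and $b_0$ satisfies (1) with tolerance $\varepsilon-2\kappa$. Choose $\eta\in(0,1/4)$ so that

- $b_0(x)\in\{0,1\}\cup[2\eta,1-2\eta]$;
- $|w-w'|\le\eta$ implies $|s(h,w)-s(h,w')|<\kappa$ for all $h$.

Call a function *wide* on a set if it takes values below $\eta$ and above $1-\eta$ there. Declare a function on a fibre good if it is wide and satisfies (1) with tolerance $\varepsilon-\kappa$.

It suffices to extend $b_0$ to a map good over $B$. Indeed, we can then compose with the map $I\to I$ that is $0$ on $[0,\eta]$, is $1$ on $[1-\eta,1]$, is the identity on $[2\eta,1-2\eta]$, and is linear in between.

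By (P2), Tietze's theorem and the openness of $q$, each $h$ has a map $\sigma_h:Y\to I$ that, over a neighbourhood $G_h$, is wide on every fibre and satisfies (1) with tolerance $\varepsilon-2\kappa$. Let $\sigma_{q(x)}$ extend $b_0$.

To apply Lemma 2.2, let $\sigma,\tau$ be two of these maps, and let $h$ lie in both of their neighbourhoods. On $L_h$, the difference $\sigma-\tau$ exceeds $-\eta$ at a maximum of $\sigma$, and is less than $\eta$ at a maximum of $\tau$. So $|\sigma-\tau|<\eta$ at some $y_0\in L_h$.

In a composant of $L_h$ not containing $y_0$, choose a continuum $C$ on which both maps are wide. Choose an open $U\ni y_0$ with $\overline U\cap C=\emptyset$ and $|\sigma-\tau|<\eta$ on $U$. By Lemma 3.1, every fibre over a small neighbourhood $O$ of $h$ meets $U$, and contains a continuum that misses $U$ and on which both maps are wide.

Given $S\subset N\subset O$, apply Lemma 2.1 to $q^{-1}S$, $q^{-1}N$ and $U$. Put $\rho=\lambda\sigma+(1-\lambda)\tau$. At each point, $\rho$ is within $\eta$ of $\sigma$ or of $\tau$. On any continuum missing $U$, it coincides with one of them. Hence $\rho$ is good over $N$, and it is the required graft. ∎

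## 4. The recursion map

Put $Q=I^{11}$ and
$$R=\{(\xi,\xi')\in Q^2:\|\xi-\xi'\|\ge1/3\}.$$
The set $R$ is the union of the convex sets $\{\pm(\xi_i-\xi_i')\ge1/3\}$, and any two of these with different $i$ meet. So $R$ is a continuum. Both of its projections are onto $Q$.

Call a continuum in $I^2$ *spanning* if both of its projections are onto. Any two spanning continua meet, since one joins the left and right sides of the square and the other joins the top and bottom.

**Lemma 4.1.** *There is a map $\Phi:Q\times Q\times I\to Q$ with the following properties.*

- **(Φ1)** *Each path $\Phi(\xi,\zeta,\cdot)$ starts at $0$ and is onto $Q$.*
- **(Φ2)** $\|\Phi(\xi,\zeta,w)-\Phi(\xi',\zeta',w)\|\le\frac12\|\xi-\xi'\|+\frac12\|\zeta-\zeta'\|$.
- **(Φ3)** *If $(\xi,\xi'),(\zeta,\zeta')\in R$ and $s,s':I\to I$ are onto, then the set*
$$\{(w,w'):(\Phi(\xi,\zeta,s(w)),\Phi(\xi',\zeta',s'(w')))\in R\}$$
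*contains a spanning continuum.*

*Proof.* Consider the $242$ functions $(\xi_i+\zeta_j)/2$ and $(\xi_i+1-\zeta_j)/2$ from $Q^2$ to $I$. Index them as $\ell_\nu$ by distinct nonzero vertices $\nu$ of $I^8$, of which there are $255$. Let $\psi_\nu:I^8\to I$ equal $1$ within distance $1/3$ of $\nu$ and vanish at distance at least $1/2$. Write $Q=I^2\times I^8\times I$, and put
$$\Gamma(\xi,\zeta,m)=\Big(0,\ m,\ \sum_\nu\psi_\nu(m)\ell_\nu(\xi,\zeta)\Big),\qquad m\in I^8.$$
At most one summand is nonzero, and $\Gamma(\xi,\zeta,0)=0$.

Let $E=I^2\times0\times0$ and $e=((1,1),0,0)$. The pairs in $Q\times E$ whose $I^2$-parts are at distance at least $1/3$ form a connected polyhedron in $R$, with first projection onto $Q$. Let $(\alpha,\beta)$ be a path onto this polyhedron from $(0,e)$ to $(e,0)$. Let $\gamma$ be a path in $I^8$ that starts at $0$ and visits every vertex. Using $[0,3]$ as the parameter interval, define
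$$\Phi(\xi,\zeta,w)=\begin{cases}\alpha(w)&0\le w\le1,\\ \beta(w-1)&1\le w\le2,\\ \Gamma(\xi,\zeta,\gamma(w-2))&2\le w\le3.\end{cases}$$
Properties (Φ1) and (Φ2) are immediate.

For (Φ3), first let $s,s'$ be the identity. By the hypothesis, some $\nu$ satisfies $|\ell_\nu(\xi,\zeta)-\ell_\nu(\xi',\zeta')|\ge1/3$. The point $\Gamma(\xi',\zeta',\nu)$ is $R$-related to every point of $E$. It is also $R$-related to every $\Gamma(\xi,\zeta,m)$: either $\|m-\nu\|\ge1/3$, or the last coordinates differ by at least $1/3$. Moreover, $e$ is $R$-related to all values of $\Gamma$.

Choose $w_*$ with $\gamma(w_*-2)=\nu$. By these observations, the set in (Φ3) contains the polygonal path
$$(0,1)\to(1,2)\to(1,w_*)\to(3,w_*).$$
By symmetry it contains the mirror image of this path. The two paths meet at $(w_*,w_*)$, so their union $C$ is a spanning Peano continuum.

For general $s,s'$, choose a surjection $(c,c'):\mathbb P\to C$. By (P2), there are surjections $b_n,b_n':\mathbb P\to I$ with $sb_n\to c$ and $s'b_n'\to c'$ uniformly. Any Hausdorff limit point of the continua $(b_n,b_n')(\mathbb P)$ is as required. ∎

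## 5. The continuum $X$

### Cubes and morphisms

A *node* is a finite binary word, and $|v|$ denotes its length. The *descendants* of $v$ are its extensions, including $v$ itself. Order the nodes linearly so that the descendants of $v0$ precede those of $v1$, and all of these precede $v$. The descendants of $v$ form an interval ending at $v$. The immediate predecessor of $v$ is $v1$.

Define
$$\Omega_k=\prod_{|v|<k}I\ \times\prod_{|u|=k}Q.$$
The coordinates with $|u|=k$ are the *leaf* coordinates. Write $\Omega_k^{\le t}$ and $\Omega_k^{<t}$ for the subproducts over the nodes $\le t$ and $<t$.

Let $\pi_{k,k+1}:\Omega_{k+1}\to\Omega_k$ keep the coordinates $z_v$ with $|v|<k$, and give each leaf $u$ the value $\Phi(z_{u0},z_{u1},z_u)$. Write $\pi_{k,l}:\Omega_l\to\Omega_k$ for the composites. The $t$-coordinate of $\pi_{k,l}(z)$ depends only on the coordinates of $z$ at descendants of $t$. By (Φ2),
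$$\text{changing one leaf coordinate of }z\text{ moves }\pi_{k,l}(z)\text{ by at most }2^{k-l}.\tag{2}$$

A *fold* of $\Omega_l$ is a self-map $s$ that fixes the leaf coordinates and whose $v$-coordinate, for each $|v|<l$, is given by a full map $s_v:\Omega_l^{<v}\times I\to I$. A *morphism* $\Omega_l\to\Omega_k$ is a map $\pi_{k,l}s$ with $s$ a fold.

Folds are closed under composition. If $s$ is a fold of $\Omega_k$, then $s\pi_{k,l}=\pi_{k,l}\tilde s$, where the fold $\tilde s$ has coordinates $s_v\pi_{k,l}$ for $|v|<k$ and fixes the other coordinates. So morphisms are closed under composition.

A morphism $f:\Omega_l\to\Omega_k$ induces maps $f^{\le t}:\Omega_l^{\le t}\to\Omega_k^{\le t}$ for $|t|\le k$. These are onto by (Φ1). For $|v|<k$, the coordinate $f_v$ is full, and we write $f^{<v}=f^{\le v1}$.

Call a surjection $\chi:I\to I$ *$\delta$-crooked* if, whenever two subintervals meet, the image of one lies within $\delta$ of the image of the other. The usual crooked maps have this property, so such maps exist for every $\delta>0$. Precomposition with a surjection of $I$ preserves it.

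**Lemma 5.1.** *For each $k$ and $\delta>0$, there is a morphism $f:\Omega_{k+1}\to\Omega_k$ such that:*

1. *each $f^{\le t}$ is at distance less than $\delta$ from a map that factors through a finite tree;*
2. *if $|v|<k$ and a continuum $C\subset\Omega_{k+1}^{\le v}$ has $\operatorname{diam}f^{<v}(C)\ge3\delta$, then $f_v(C)=I$;*
3. *each map $f_v(h,\cdot)$, $|v|<k$, is $\delta$-crooked.*

*Proof.* We define the coordinates $s_t$, $|t|\le k$, of the fold in increasing order. Put $H=\Omega_{k+1}^{<t}$, and let $g:H\to\Omega_k^{<t}$ consist of the coordinates of $f$ already defined. Inductively, there are a finite tree $T$ with a path metric and maps $\theta:H\to T$ and $\alpha:T\to\Omega_k^{<t}$ with $d(g,\alpha\theta)<\delta$. At the first node, $T$ is a point.

We will choose a full map $c:H\times I\to I$ and have $f_t(h,w)=\Psi(h,c(h,w))$, with $\Psi$ as follows.

If $|t|=k$, put $s_t=c$ and $\Psi(h,w)=\Phi(h_{t0},h_{t1},w)$.

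If $|t|<k$, put $s_t=f_t$, where
$$\Psi(h,w)=\chi\Lambda\big(w+M\varphi\theta(h)\big).$$
Here $\chi$ is $\delta$-crooked, $\Lambda:\mathbb R\to I$ is onto with period $1$, and $\varphi$ is the distance from a root of $T$. On a subcontinuum of $T$, the function $\varphi$ varies by at least half the diameter. So we can choose $M$ such that $M\varphi$ varies by at least $2$ on every subcontinuum whose $\alpha$-image has diameter at least $\delta$. Then, for every full $c$, the map $s_t$ is full and conclusions 2 and 3 hold.

It remains to choose $c$ so that conclusion 1 holds. In both cases $\Psi(h,0)=\psi\theta(h)$ for some map $\psi$ on $T$.

Cover $H$ by finitely many small open sets $O_i$, and pick $h_i\in O_i$. Choose pairwise disjoint open intervals $J_i\subset I$. Using a closed shrinking of $(O_i)$, choose a full $c$ with compact support in $\bigcup_iO_i\times J_i$. Choose $\lambda:H\times I\to I$ with compact support in the same union and equal to $1$ on the support of $c$.

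Form a tree $T'$ by attaching to $T$ a copy $I_i$ of $I$, with its endpoint $0$ at $\theta(h_i)$, for each $i$. Define a map $\theta':H\times I\to T'$ as follows.

- Outside $\bigcup_iO_i\times J_i$, put $\theta'(h,w)=\theta(h)$.
- On $O_i\times J_i$, where $c=0$, take the point a fraction $\lambda(h,w)$ of the way from $\theta(h)$ to $\theta(h_i)$.
- On $O_i\times J_i$, where $c>0$, take the point $c(h,w)$ of $I_i$.

Define $\alpha'=(\alpha,\psi)$ on $T$, and $\alpha'(w)=(\alpha\theta(h_i),\Psi(h_i,w))$ on $I_i$. By uniform continuity, the distance from $\alpha'\theta'$ to $(\alpha\theta,f_t)$ tends to zero with the mesh of $(O_i)$. So $d(\alpha'\theta',f^{\le t})<\delta$ for a fine cover. ∎

### The inverse limit

Choose morphisms $f_{k,k+1}$ successively by Lemma 5.1, with constants $\delta_k$. Write $f_{n,k}$ for their composites. Take $\delta_k$ so small that each $f_{n,k}$, $n\le k$, sends sets of diameter at most $3\delta_k$ to sets of diameter less than $2^{-k}$. Put
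$$X=\varprojlim\Omega_k,\qquad X^{\le t}=\varprojlim\Omega_k^{\le t},\qquad X^{<v}=X^{\le v1}.$$
Write $p_k$ for the projections from these limits to their $k$th terms. They are onto, as are the natural maps $X\to X^{\le v}$ and $q_v:X^{\le v}\to X^{<v}$.

By the choice of $\delta_k$, in each of these limits, points whose $p_k$-images are within $3\delta_k$ become uniformly close as $k\to\infty$.

**Lemma 5.2.** *Each $X^{\le t}$, including $X$ itself, is tree-like. Each $q_v$ is a pseudo-arc family.*

*Proof.* If $d(f_{k,k+1}^{\le t},\alpha\theta)<\delta_k$, then the point-inverses of $\theta p_{k+1}$ have $p_k$-images of diameter at most $2\delta_k$. This proves tree-likeness. In particular, $\dim X^{<v}\le1$.

A fibre $L_h$ of $q_v$ is an inverse limit of arcs with surjective bonding maps. Thus $p_k(L_h)=\{p_k(h)\}\times I$ for all $k>|v|$. It follows that $L_h$ depends continuously on $h$, so $q_v$ is open.

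Suppose two subcontinua of $L_h$ meet. By Lemma 5.1(3), for every $k>|v|$ the $p_k$-image of one lies within $\delta_k$ of that of the other. One alternative holds infinitely often, so the subcontinua are nested. By (P1), $L_h$ is a pseudo-arc.

Finally, let a continuum $C\subset X^{\le v}$ meet $L_h$ without being contained in it. For large $k$, its projection to $\Omega_k^{<v}$ has diameter greater than $3\delta_k$. Using an order arc, choose a subcontinuum of $C$ that meets $L_h$ and for which this diameter is exactly $3\delta_k$. Lemma 5.1(2), applied to its $p_{k+1}$-image, shows that $p_k(L_h)$ lies within $3\delta_k$ of $p_k(C)$. Hence $L_h\subset C$. ∎

**Proposition 5.3.** *$X$ is not chainable.*

*Proof.* Fix $l$ and write $f_{0,l}=\pi_{0,l}s$. Define maps $G_t:\Omega_l\to Q$ by $G_u(z)=z_u$ at the leaves and $G_v=\Phi(G_{v0},G_{v1},s_v)$ elsewhere. Then $G_t$ depends only on the coordinates $\le t$, and $G_\emptyset=f_{0,l}$.

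By induction on $t$, $|t|\le l$, we construct a continuum $Z_t\subset(\Omega_l^{\le t})^2$ whose first projection is onto and such that
$$(G_{t'}(z),G_{t'}(z'))\in R\qquad\text{for all }(z,z')\in Z_t\text{ and }t'\le t.$$
Let $Z^-$ be the preceding continuum, initially a point. At a leaf, take $Z_t=Z^-\times R$.

At any other node, for $(h,h')\in Z^-$, let $D(h,h')$ be the union of all spanning continua contained in
$$\{(w,w'):(G_t(h,w),G_t(h',w'))\in R\}.$$
It is nonempty by (Φ3), and connected because spanning continua meet. Let $Z_t$ be the set with fibre $D(h,h')$ over $(h,h')$. It is closed because limits of spanning continua are spanning. It maps onto $Z^-$ with connected fibres, so it is a continuum. Its first projection is onto.

Now suppose $X$ is chainable. Then some map $e:X\to I$ satisfies $e(x)\ne e(x')$ whenever $(p_0x,p_0x')\in R$. By compactness, this persists under small perturbations of $e$. So we may assume $e=e'p_l$ for some $l$.

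The function $e'(z)-e'(z')$ then has no zero on $Z_\emptyset$. But it is nonnegative when $z$ maximizes $e'$, and nonpositive when $z$ minimizes $e'$. This contradicts the connectedness of $Z_\emptyset$. ∎

## 6. Homogeneity

### Labellings

For a node $u$ of length $k$, let $F_u:X\to Q$ be the $u$-coordinate of $p_k$. Writing $f_{k,k+1}=\pi_{k,k+1}s$, let $W_u:X\to I$ be the $u$-coordinate of $sp_{k+1}$. Then
$$F_u=\Phi(F_{u0},F_{u1},W_u).$$

A *$v$-function* is a map $X\to I$ induced by a full map on $X^{\le v}$. For example, $W_v$ is a $v$-function. A *labelling* is a family $a=(a_v)$ of $v$-functions with $a_v=W_v$ for all but finitely many $v$.

A labelling determines maps $F_u^a:X\to Q$ by the rules
$$F^a_u=F_u\ \text{ for all sufficiently long }u,\qquad F_u^a=\Phi(F^a_{u0},F^a_{u1},a_u).$$
The map $F^a_u$ factors through $X^{\le u}$ and depends only on the labels at descendants of $u$.

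Let $a[k]:X\to\Omega_k$ have coordinates $a_v$ for $|v|<k$ and $F^a_u$ for $|u|=k$. Then $\pi_{k,l}a[l]=a[k]$. Maps of the form $a[k]$ are called *admissible*.

The projection $p_k$ is admissible. Indeed $p_k=c[k]$, where $c_v=(p_k)_v$ for $|v|<k$ and $c_v=W_v$ otherwise. For $l\ge k$, each $c_v$ with $|v|<l$ has the form $s_vp_l$ with $s_v$ full, because morphisms compose. These $s_v$ define a fold $s$ of $\Omega_l$ with
$$sp_l=c[l],\qquad f_{k,l}=\pi_{k,l}s.\tag{3}$$

**Lemma 6.1.** *Let $A:X\to\Omega_k$ be admissible and let $\varepsilon>0$.*

- **(a)** *For all large $l$, some morphism $g:\Omega_l\to\Omega_k$ satisfies $d(gp_l,A)<\varepsilon$.*
- **(b)** *For every morphism $g:\Omega_l\to\Omega_k$, some admissible $B:X\to\Omega_l$ satisfies $d(gB,A)<\varepsilon$.*
- **(c)** *Some homeomorphism $H$ of $X$ satisfies $d(p_kH,A)<\varepsilon$.*

*Proof.* Write $A=a[k]$.

(a) Choose $j\ge k$ with $a_v=W_v$ for $|v|\ge j$. For large $l$, approximate each $a_v$, $|v|<j$, by a map $s_vp_l$ with $s_v:\Omega_l^{\le v}\to I$. Each $s_v(h,\cdot)$ is nearly onto, so a slight stretch of $I$ makes $s_v$ full. For $j\le|v|<l$, choose a full $s_v$ with $s_vp_l=W_v$.

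The map $\pi_{j,l}sp_l$ has the same leaf coordinates as $a[j]$, and its other coordinates are as close as we like to those of $a[j]$. Take $g=\pi_{k,l}s$.

(b) Write $g=\pi_{k,l}s$. Put $b_v=a_v$ for $|v|\ge l$, so that $b[l]$ and $a[l]$ have the same leaf coordinates. Define the remaining $b_v$ in increasing order.

The coordinates of $b[l]$ before $v$ give a map $\beta:X^{<v}\to\Omega_l^{<v}$. Apply Lemma 3.2 to $a_v$ and the full map $(h,w)\mapsto s_v(\beta(h),w)$. This gives a $v$-function $b_v$ with $s_vb[l]$ as close as we like to $a_v$. Thus $sb[l]$ is close to $a[l]$, and we take $B=b[l]$.

(c) This is the usual approximate intertwining argument [Mi]. Put $l_0=k$. By (a), choose $l_1>l_0$ and a morphism $g_0:\Omega_{l_1}\to\Omega_{l_0}$ with $d(g_0p_{l_1},A)<\varepsilon/2$.

Given $g_n:\Omega_{l_{n+1}}\to\Omega_{l_n}$, apply (b) to $p_{l_n}$ and then apply (a). This gives $l_{n+2}>l_{n+1}$ and a morphism $g_{n+1}:\Omega_{l_{n+2}}\to\Omega_{l_{n+1}}$ with
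$$d(g_ng_{n+1},f_{l_n,l_{n+2}})<\varepsilon_n.$$
We choose $\varepsilon_n$ as follows. There are finitely many composites of bonding maps and $g_0,\dots,g_{n-1}$ with domain $\Omega_{l_n}$, including the identity. Each of them must send $\varepsilon_n$-close points to $2^{-n-2}\varepsilon$-close points.

For fixed $i$, the terms of the sequence $f_{i,l_n}g_np_{l_{n+1}}$ with indices $n$ and $n+2$ then differ by at most $(2^{-n-2}+2^{-n-3})\varepsilon$. The even and odd subsequences therefore converge to $p_iH$ and $p_iH'$, for maps $H,H':X\to X$.

The same estimates show that, for even $n$, the map $p_iHH'$ is within $O(2^{-n})$ of $f_{i,l_n}g_ng_{n+1}p_{l_{n+2}}$, and hence of $p_i$. So $HH'$ is the identity, and likewise $H'H$. Finally, $d(p_kH,g_0p_{l_1})\le\varepsilon/2$. ∎

### Moving one point to a nearby point

To send $x$ to $y$, we may have to make large changes in every deep subtree. The next proof localizes these changes so that, at each point of $X$, at most one subtree has its output changed by much. Estimate (2) then applies.

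**Proposition 6.2.** *Let $x\in X$, $k\ge0$ and $\varepsilon>0$. There is a neighbourhood $V$ of $x$ such that, for every $y\in V$ and all large $l$, some admissible $B:X\to\Omega_l$ satisfies*
$$B(x)=p_l(y),\qquad d(f_{k,l}B,p_k)<\varepsilon.$$

*Proof.* Let $p_k=c[k]$ as above. Choose $j>k$ with $2^{k-j}<\varepsilon/2$. Choose $\delta>0$ so that $\pi_{k,j}$ sends $\delta$-close points to $\varepsilon/2$-close points.

We also write $x,y$ for their images in $X^{\le v}$. By Lemma 3.1, there is a neighbourhood $V$ of $x$ such that, for $y\in V$:

- $\|F_u(y)-F_u(x)\|<\delta$ for all $|u|=j$;
- for each $|v|<j$, there is a homeomorphism $g_v$ from the $q_v$-fibre through $x$ to the one through $y$, with $g_v(x)=y$ and $|c_vg_v-c_v|<\delta$.

Fix $y\in V$ and $l\ge j$. Let $s$ be the fold in (3). Choose $\eta>0$ so that $\pi_{j,l+1}$ sends $\eta$-close points to $\delta$-close points.

We construct a labelling $b$ with $b_v=W_v$ for $|v|>l$. Along with it, define a labelling $a$ by $a_v=s_vb[l]$ for $|v|<l$ and $a_v=b_v$ otherwise. Thus $a[l]=sb[l]$. For $|u|=j$, put
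$$N_u=\{z\in X:\|F^a_{u'}(z)-F_{u'}(z)\|<\delta\text{ for all }u'<u\text{ with }|u'|=j\}.$$
We choose $b_v$, $|v|\le l$, in increasing order, subject to three requirements.

- **(i)** The $v$-coordinates of $b[l](x)$ and $p_l(y)$ agree.
- **(ii)** If $|v|<j$, then $|a_v-c_v|<\delta$ everywhere.
- **(iii)** If $v$ descends from $u$, where $|u|=j$, then $|a_v-W_v|<\eta$ outside $N_u$.

At stage $v$ we have $a_v=\tilde s(q_v,b_v)$ for an already determined full map $\tilde s:X^{<v}\times I\to I$. For $|v|=l$, it is $\tilde s(h,w)=w$. For $|v|<l$, it is $s_v(\beta(h),w)$, where $\beta$ consists of the earlier coordinates of $b[l]$.

*Case $|v|<j$.* On the fibre through $x$, put $b_0=(p_l)_vg_v$. This is onto $I$, and $b_0(x)=(p_l)_v(y)$. By (3) and (i) at the earlier nodes, $\tilde s(q_v(x),b_0)=c_vg_v$. So Lemma 3.2, with target $c_v$ and tolerance $\delta$, gives (i) and (ii).

*Case $v$ descends from $u$, $|u|=j$.* The set $N_u$ is already determined, and it is the preimage of an open set $N\subset X^{<v}$.

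We claim that $x\in N_u$. Let $u'<u$ have length $j$. By (i) and (3), the points $a[l](x)$ and $c[l](y)$ agree at all nodes $\le u'$. Hence $F^a_{u'}(x)=F_{u'}(y)$, which is within $\delta$ of $F_{u'}(x)$. This proves the claim.

Choose a positive continuous tolerance on $X^{<v}$ that equals $\eta$ off $N$ and equals $2$ at $q_v(x)$. Some value of $b_v(x)$ makes (i) hold; when $|v|=l$, this uses (Φ1). Let $b_0$ be any surjection from the fibre through $x$ onto $I$ with that value at $x$. Since the tolerance on this fibre is $2$, Lemma 3.2 applies with target $W_v$. It gives (i) and (iii).

This completes the construction. Put $B=b[l]$. Then $B(x)=p_l(y)$ and $f_{k,l}B=a[k]$.

Fix $z\in X$. If $|u|=j$ and $z\notin N_u$, then (iii) and the choice of $\eta$ give $\|F_u^a(z)-F_u(z)\|<\delta$. If this inequality fails at some node $u'$ of length $j$, then $z\notin N_u$ for every later node $u$ of length $j$. So it fails at no more than one node.

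Together with (ii), this shows that $a[j](z)$ and $c[j](z)$ are $\delta$-close in all coordinates, except possibly one leaf coordinate. By (2),
$$\|a[k](z)-p_k(z)\|<\varepsilon/2+2^{k-j}<\varepsilon.\qquad∎$$

**Proof of Theorem A.** Let $G$ be the Polish group of homeomorphisms of $X$. The sets $\{H:d(p_kH,p_k)<\varepsilon\}$ form a neighbourhood base at its identity. Proposition 6.2 and Lemma 6.1(c) show that
$$\overline{\mathcal Ux}\text{ is a neighbourhood of }x\tag{4}$$
for every $x\in X$ and every identity neighbourhood $\mathcal U$.

Transitivity now follows by a standard category argument (compare [An]). By (4), orbit closures are open, so every orbit is dense.

Every orbit is also nonmeagre. Otherwise, cover $Gx$ by closed nowhere dense sets $K_n$. By Baire's theorem, some set $\{H:H(x)\in K_n\}$ contains a translate of an identity neighbourhood. This contradicts (4).

Orbits are analytic, so each is comeagre in some nonempty open set. The translates of that open set cover $X$, so each orbit is comeagre in $X$. Hence there is only one orbit.

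Thus $X$ is homogeneous. It is tree-like by Lemma 5.2 and not chainable by Proposition 5.3. It is hereditarily indecomposable because every homogeneous tree-like continuum is [KP]. ∎

## 7. Approximation by graphs

**Theorem 7.1.** *Let $Y$ be a nondegenerate metric continuum satisfying (H), (M) and (F). Every subcontinuum $Z\subset Y\times I^n$ that projects onto $Y$ is a Hausdorff limit of graphs of maps $Y\to I^n$.*

*Proof.* Fix an open set $W\supset Z$. For $L\subset Y$, write $Z_L=Z\cap(L\times I^n)$. We use the following terms.

- A *section over $L$* is a map $\sigma:Y\to I^n$ whose graph over $L$ lies in $W$.
- Maps $\sigma,\tau$ *touch at $x$* if the segment $\{x\}\times[\sigma(x),\tau(x)]$ lies in $W$.
- A map *follows* $(x,t)$ if it touches the constant map $t$ at $x$.
- Two sections over a subcontinuum $L$ are *linked over $L$* if they are joined by a finite chain of sections over $L$ in which consecutive terms touch somewhere on $L$.

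Touching and following are open conditions.

**Step 1: three properties of linking.**

**(L1)** If a section over $L$ follows $(x,t)$, where $x\in L$, a bump function modifies it to a linked section with value $t$ at $x$. So any two sections over $L$ that follow $(x,t)$ are linked. Denote their linking class, when they exist, by $[x,t]_L$.

**(L2)** A chain $\tau=\rho_0,\dots,\rho_k=\sigma$ that links two sections over $L$ also links them over all continua near $L$. Let $D$ be a closed union of such continua, and let $N\supset D$ be an open set over which all $\rho_i$ are sections. Then some section over $N$ equals $\sigma$ near $D$ and equals $\tau$ off $N$.

To see this, start with $\rho=\tau$. Suppose $\rho$ equals $\rho_{i-1}$ on an open set $N'$ with $D\subset N'\subset N$. Apply Lemma 2.1 to $D$, $N'$ and the set where $\rho_{i-1},\rho_i$ touch. Replace $\rho$ by $\lambda\rho_i+(1-\lambda)\rho$, and continue.

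**(L3)** If $L\subsetneq L'$, then sections over $L'$ that are linked over $L$ are linked over $L'$. Indeed, apply (L2) with $D=L$ and $N\not\supset L'$. The resulting section over $L'$ agrees somewhere on $L'$ with each of the given ones.

**Step 2: a minimal counterexample.** Call a subcontinuum $K$ *solvable* if every point of $Z_K$ is followed by a section over $K$. Points are solvable. If $K$ is solvable, finitely many sections suffice, and they work over a neighbourhood of $K$.

Suppose $Y$ is not solvable. By the last observation and Zorn's lemma, there is a minimal unsolvable subcontinuum $K$. For a proper subcontinuum $L$ of $K$, put
$$\Sigma(L)=\{[z]_L:z\in Z_L\}.$$

Every component of $Z_L$ projects onto $L$; this is Cook's observation [Co]. Indeed, along an order arc from a point of $Z_L$ to $Z$, all projections are comparable with $L$, so one of them equals $L$. The class $[z]_L$ is locally constant on $Z_L$. Hence, for any $x\in L$, every class in $\Sigma(L)$ is attained over $x$.

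Write $Z$ as a finite union of compact sets $Z_i$, with $Z_i\subset U_i\times C_i\subset W$ and $C_i$ convex. Pick $t_i\in C_i$. Choose a nonempty relatively open set $V\subset K$ that is contained in or disjoint from the projection of each $Z_i$. Let $J$ index the projections that contain $V$.

If $x\in V\cap L$ and $z\in Z_i$ lies over $x$, a section through $z$ follows $(x,t_i)$. Thus $i\mapsto[x,t_i]_L$ maps $J$ onto $\Sigma(L)$. By (L1)–(L3), an equality
$$[x,t_i]_L=[x,t_j]_L\tag{5}$$
persists when $(x,L)$ is slightly perturbed, and when $L$ is enlarged to another proper subcontinuum of $K$.

**Step 3: a finite covering.** Among the proper subcontinua of $K$ that meet $V$, choose $L_0$ with $m=|\Sigma(L_0)|$ least. Pick $x_0\in L_0\cap V$.

Fix a Whitney map $\mu$ for $Y$. By (H), each Whitney level is a continuous decomposition of $Y$. So, for $x\in K$ near $x_0$, the continuum through $x$ of size $\mu(L_0)$ is near $L_0$. By the persistence of (5) and the minimality of $m$, every proper subcontinuum $L\subset K$ that passes near $x_0$ and has $\mu(L)\ge\mu(L_0)$ satisfies $|\Sigma(L)|=m$.

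Let $B$ be a Whitney level of $K$ at a height slightly below $\mu(K)$. Every member of $B$ passes near $x_0$, so $|\Sigma(L)|=m$ for all $L\in B$. The quotient map $q:K\to B$ is open and monotone. Since $B$ is closed in a Whitney level of $Y$, (M) gives $\dim B\le1$.

Sections representing the $m$ classes of $\Sigma(L)$ represent all classes of $\Sigma(L')$ for nearby $L'\in B$, again by the persistence of (5). By counting, they represent each class exactly once. By (L2), any two such local enumerations differ by a locally constant permutation. Thus $\bigsqcup_{L\in B}\Sigma(L)$ is an $m$-sheeted covering of $B$.

This covering is trivial. To see this, pull it back to $K$. By (M), $\dim Y\le1$. So the pullback is described by constant transition permutations on the trace of a fine closed cover of $Y$ with no triple intersections. Assigning arbitrary permutations to the remaining pairs extends it to $Y$. It is therefore trivial by (F). A trivialization is constant along the connected fibres of $q$, so it descends to $B$.

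**Step 4: gluing.** Given $z=(x,t)\in Z_K$, take the sheet through $[z]_{q(x)}$. For each $L\in B$, choose a section $\sigma_L$ representing this sheet near $L$, with $\sigma_{q(x)}$ following $z$.

Declare a map on a fibre good if its graph lies in $W$. By (L2), the $\sigma_L$ can be grafted onto one another. Lemma 2.2 and Tietze's theorem give a section over $K$ that follows $z$. This contradicts the choice of $K$. Hence $Y$ is solvable.

**Step 5: density.** Given $z_1,\dots,z_r\in Z$, choose sections $\sigma_i$ over $Y$ whose graphs contain $z_i$. They are all linked over $Y$, since $Z$ is connected.

In distinct composants of $Y$, choose proper subcontinua $L_i$ close to $Y$. Then $\sigma_i$ is linked to $\sigma_1$ over $L_i$, and the graph of $\sigma_i$ over $L_i$ passes as near $z_i$ as we like. Apply (L2) in disjoint neighbourhoods of the $L_i$. This gives a map whose graph lies in $W$ and passes near every $z_i$. Since $W$ and the $z_i$ were arbitrary, the theorem follows. ∎

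Every tree-like continuum satisfies (M), by McLean's theorem that confluent images of tree-like continua are tree-like [Mc]. It also satisfies (F), because each finite covering is pulled back from a tree.

**Proof of Theorem C.** Let $f:C\to Y$ be onto, with $C$ chainable and $Y$ nondegenerate and hereditarily indecomposable. By Cook's observation $f$ is confluent, so $Y$ is tree-like by McLean's theorem.

Given $\varepsilon>0$, choose $e:C\to I$ whose point-inverses have $f$-images of diameter less than $\varepsilon$. Put $Z=(f,e)(C)\subset Y\times I$. All slices $\{y:(y,t)\in Z\}$ have diameter less than $\varepsilon$. By compactness, the same holds for closed sets sufficiently near $Z$. Theorem 7.1 therefore gives an $\varepsilon$-map $Y\to I$. So $Y$ is chainable, and (P1) applies. ∎

## 8. The model companion

Continua are now only assumed to be Hausdorff. Let $\mathcal K$ be the class of nondegenerate continua satisfying (H), (M) and (F). We have seen that it contains every nondegenerate hereditarily indecomposable tree-like metric continuum.

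**Lemma 8.1.** *Every metrizable $Y\in\mathcal K$ is co-existentially closed.*

*Proof.* Let $f:Y'\to Y$ be a surjection of continua, and let $a:Y\to I^m$ and $b:Y'\to I^n$ be maps. Apply Theorem 7.1 to $(f,b)(Y')$. It gives maps $\sigma:Y\to I^n$ for which $(a,\sigma)(Y)$ is arbitrarily close to $(af,b)(Y')$ in the Hausdorff metric.

The value of a quantifier-free formula at a commuting self-adjoint tuple depends continuously on its joint spectrum. After taking real and imaginary parts and rescaling, it follows that $C(Y)\to C(Y')$ is existential. ∎

**Lemma 8.2.** *$\mathcal K$ is closed under ultracoproducts and co-existential images.*

*Proof.* Both operations preserve being a nondegenerate continuum [Ba1]. Call a statement of the following form a *cover statement*:

> For all closed sets $F_1,\dots,F_m$ such that specified subfamilies cover the space and specified subfamilies have empty intersection, there are closed sets $A_1,\dots,A_r$ such that specified subfamilies of the $A_k$ cover the space or specified $F_i$, and specified subfamilies of all these sets have empty intersection.

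Both operations preserve cover statements, by the argument of [Ba1, Theorem 2.6], which we recall. A finite family of closed sets can be enlarged to members of any lattice base without changing its nerve.

For an ultracoproduct, enlarge the $F_i$ to ultraproducts of closed sets, and choose witnesses coordinatewise.

For a co-existential map $f:Y'\to Y$, let $g$ map an ultracopower of $Y$ onto $Y'$ so that $fg$ is the codiagonal map. Pull back along $g$ the witnesses for the sets $f^{-1}F_i$. These are witnesses for the ultrapowers of the $F_i$. Enlarge them to ultraproducts of closed sets and apply Łoś's theorem.

It remains to express (H), (F) and (M) by cover statements.

**(H).** We use the Krasinkiewicz–Minc criterion ([KM]; see [HMP] for Hausdorff spaces). It says that $Y$ is hereditarily indecomposable exactly when the following holds. For disjoint closed sets $F,F'$ with open neighbourhoods $U,U'$, there is a closed cover $A_0,A_1,A_2$ with
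$$F\subset A_0,\quad F'\subset A_2,\quad A_0\cap A_2=\emptyset,\quad A_0\cap A_1\subset U',\quad A_1\cap A_2\subset U.$$
Passing to the complements of $U$ and $U'$ makes this a cover statement.

**(F).** Every $n$-sheeted covering is given by a finite closed cover $(F_i)$ and a cocycle of constant permutations $g_{ij}\in S_n$ on its nerve. It has a section exactly when there are closed sets $A_{i,k}$, $k\le n$, with $F_i\subset\bigcup_kA_{i,k}$ and
$$F_i\cap F_j\cap A_{i,k}\cap A_{j,l}=\emptyset\quad\text{whenever }k\ne g_{ij}(l).$$
This gives one cover statement for each finite complex with a cocycle. If all finite coverings of a continuum have sections, then all are trivial, since sheets can be removed one at a time.

**(M).** We show that, given (H), property (M) is equivalent to the following.

> (∗) If closed sets $F_1,\dots,F_m$ cover $Y$ and each $G_i$ is a closed set disjoint from $F_i$, then there is a closed cover $A_1,\dots,A_m$, with $A_i\cap G_i=\emptyset$, such that no component of any $F_i$ meets three of the $A_j$.

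The last clause says that each $F_i$ is covered by pairwise disjoint closed sets $C_{i,S}$, indexed by the sets $S$ of at most two indices, with $C_{i,S}\cap A_j=\emptyset$ for $j\notin S$. So (∗) is a family of cover statements.

Assume (∗). Let $q:Y\to B$ be a monotone surjection, and let $(U_i)$ be a finite open cover of $B$ with closed shrinking $(B_i)$. Apply (∗) to $F_i=q^{-1}B_i$ and $G_i=Y\setminus q^{-1}U_i$. The sets $q(A_i)$ form a closed shrinking of $(U_i)$ with no triple intersections. Thus $\dim B\le1$.

Conversely, assume (H) and (M), and let $F_i,G_i$ be given. Identify two points if they lie in the same component of some $F_i$. This relation is closed. By (H), it is transitive and each class is a component of some $F_i$. It therefore defines a monotone Hausdorff quotient $q:Y\to B$, and the open sets $B\setminus q(G_i)$ cover $B$. By (M), they have a closed shrinking with no triple intersections. Its preimage witnesses (∗). ∎

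**Proof of Theorem B.** By Lemma 8.2, the algebras $C(Y)$ with $Y\in\mathcal K$ are closed under ultraproducts and ultraroots. So they form an elementary class. It contains $C(\mathbb P)$, which proves that 3 implies 2.

Let $Y\in\mathcal K$. Every finite tuple of $C(Y)$ lies in a separable elementary subalgebra $C(Y_0)$. Then $Y_0$ is a metrizable member of $\mathcal K$, so $C(Y_0)$ is existentially closed by Lemma 8.1. Hence $C(Y)$ is existentially closed, and 2 implies 1. By Robinson's test [Ba1, Theorem 5.1], every surjection between members of $\mathcal K$ is co-elementary.

By Hart's theorem ([Ha]; see [EGV, §1.1]), every continuum $Y$ is the image of a continuum $Y'$ with $C(Y')\equiv C(\mathbb P)$. Such a $Y'$ lies in $\mathcal K$. If $Y$ is co-existentially closed, then $Y\in\mathcal K$ by Lemma 8.2. The map $Y'\to Y$ is then co-elementary. So 1 implies 3.

Thus the models of $\mathrm{Th}(C(\mathbb P))$ are exactly the existentially closed models of the universal theory of continua. It is therefore the model companion of that theory. ∎

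In particular, the homogeneous continuum $X$ of Theorem A has the same first-order theory as the pseudo-arc, yet by Theorem C it is not even a continuous image of the pseudo-arc.
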